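\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\Aut}{\mathbf{Aut}}
\newcommand{\Str}{\mathbf{Str}}
\newcommand{\Isom}{\mathbf{Isom}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\kb}{\overline{k}}
\newcommand{\head}[1]{\vskip2mm\noindent{\bf #1 :}}
\begin{document}
\title{\bf Rationality of some exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent\it
Let $A$ be an Albert algebra over a field $k$ of any characteristic. We prove that the structure group of $A$, its commutator subgroup and its adjoint group are rational varieties over $k$, and that the automorphism group of $A$ is rational as well. Thus every simple group of type $F_4$ is rational, and so is every simple group with Tits index $E^{78}_{8,2}$ or $E^{78}_{7,1}$. The structure group was known to be $R$-trivial, while for $F_4$ even $R$-triviality was known only in special cases. On the way we prove the Skolem-Noether theorem for isotopic embeddings of cubic \'etale algebras in Albert algebras, which answers a question of Garibaldi and Petersson.
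\end{abstract}

\section{\bf Introduction}
The purpose of this paper is to show that the algebraic groups attached to an Albert algebra $A$ over a field $k$ are {\bf rational}, that is, birationally isomorphic over $k$ to affine spaces. These groups are the automorphism group $\Aut(A)$, of type $F_4$, and the structure group $\Str(A)$ together with its commutator subgroup and its adjoint group, of type $E_6$. We make no assumption on $A$ or on $k$.

A rational group is $R$-trivial, and it is this weaker property that has been studied so far, because of its relation to the {\bf Kneser-Tits conjecture} and the {\bf Tits-Weiss conjecture}. Thakur proved that $\Str(A)$ is $R$-trivial when $A$ is a first Tits construction or is reduced (\cite{Th2}). This was extended to all Albert algebras by Alsaody, Chernousov and Pianzola (\cite{ACP1}) and, independently, by Thakur (\cite{Th3}). The two conjectures for groups with index $E^{78}_{8,2}$ and $E^{78}_{7,1}$ followed.

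Less was known for $\Aut(A)$. It is $R$-trivial for first constructions (\cite{ACP2}, \cite{Th4}), and further cases, among them algebras isomorphic to all their isotopes, are treated in (\cite{Th5}). For earlier rationality results on exceptional groups we refer to Chernousov and Platonov (\cite{CP}). As far as we know, the $R$-triviality of $\Aut(A)$ was open in general, and for a division algebra $A$ neither $\Aut(A)$ nor $\Str(A)$ was known to be even stably rational.

Our proof does not use the $R$-triviality theorems, and it has two main steps. The first concerns the group ${\bf H}$ of type $D_4$ that fixes a cubic \'etale subalgebra $L\subset A$. We translate ${\bf H}$ by a general automorphism $g_0$. The vectors fixed by the elements of ${\bf H}g_0$ sweep out an intersection of two quadrics, which is rational because it contains the fixed subalgebra of $g_0$. The elements that fix a given general vector form a coset of a group of type $A_2$. This gives the rationality of ${\bf H}$, and then that of $\Aut(A)$.

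The second step is a Skolem-Noether theorem. Over a separable closure, an embedding of $L$ in an isotope of $A$ is a triangle in the octonion projective plane. Two general triangles are inscribed in a canonical third one, and a triangle inscribed in another lies with it in a $9$-dimensional subalgebra of an isotope. This reduces the Skolem-Noether problem to dimension $9$. For a well chosen $L$, it follows that $\Str(A)$ is birational to the product of ${\bf H}$ and a rational variety.

\head{Remark} The idea of composing an element of ${\bf H}$ with an auxiliary automorphism, and then using the $9$-dimensional subalgebra generated by $L$ and the fixed points of the composite, is due to Thakur (\cite{Th1}, \cite{Th5}). In his arguments $L$ is cyclic and the auxiliary automorphism extends a generator of its Galois group. Garibaldi and Petersson (\cite{GP}) proved a Skolem-Noether theorem for isomorphic embeddings of $L$ in $A$, and for isotopic embeddings in $9$-dimensional algebras. They asked about isotopic embeddings in $A$; see also the introduction of (\cite{ACP1}).

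\head{Plan of the paper} \S 2 collects the known facts that we use and ends with the statements of our results. In \S 3 we prove that ${\bf H}$ and $\Aut(A)$ are rational. \S 4 contains the Skolem-Noether theorem, and \S 5 the proof of the main theorem. The groups with index $E^{78}_{8,2}$ and $E^{78}_{7,1}$ are treated in \S 6, and some consequences are listed in \S 7.

\section{\bf Preliminaries and results}
General references are (\cite{GPR}), (\cite{KMRT}) and (\cite{SV}); the first of these works in all characteristics. We write $k_s\subset\kb$ for a separable and an algebraic closure of $k$, and $X\sim Y$ when $X$ and $Y$ are birationally isomorphic over $k$. All algebraic groups are taken with their smooth structure. The index $j$ is read modulo $3$.

\head{Albert algebras} An Albert algebra $A$ is a cubic norm structure of dimension $27$. It has a unit $1$, a cubic norm $N$, a quadratic adjoint $x\mapsto x^\#$ and a nondegenerate trace form $T(x,y)$. Put $x\times y=(x+y)^\#-x^\#-y^\#$ and $U_xy=T(x,y)x-x^\#\times y$. The trilinear form $T(x\times y,z)$ is symmetric, and $N(U_xy)=N(x)^2N(y)$. The identity $x^{\#\#}=N(x)x$ linearizes to
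$$(x\times y)^\#+x^\#\times y^\#=T(x^\#,y)y+T(x,y^\#)x.$$
Hence, if $x^\#=y^\#=0$, then for all $z$
\begin{equation}\label{rank1}
(x\times y)^\#=0,\qquad (x\times y)\times(x\times z)=T(x\times y,z)\,x .
\end{equation}
A subalgebra is a subspace that contains $1$ and is stable under $\#$. A linear bijection that preserves $1$, and either $\#$ or $N$, is an isomorphism.

\head{Frames and coordinates} A {\bf frame} is a triple $(c_1,c_2,c_3)$ with $c_j^\#=0$, $c_{j+1}\times c_{j+2}=c_j$ and $c_1+c_2+c_3=1$. A {\bf cubic \'etale subalgebra} is a subalgebra that is spanned by a frame over $k_s$. We call $x\in A$ {\bf separable} if the polynomial $N(t1-x)$ is separable. In that case $k[x]=k1+kx+kx^\#$ is a cubic \'etale subalgebra. The separable elements form a dense open subset of $A$.

Given a frame $(c_j)$ of $A_{k_s}$, there is an isomorphism of $A_{k_s}$ with the algebra $\mathcal H_3(C)$ of hermitian matrices over the split octonions $C$ that takes the $c_j$ to the diagonal matrix units. Let $n$ and $t$ be the norm and trace of $C$, and let $a[j]$ be the hermitian matrix with $a\in C$ in position $(j+1,j+2)$. For $x=\sum\alpha_jc_j+\sum a_j[j]$ we have
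\begin{equation}\label{coord}
\begin{split}
x^\#&=\sum\big(\alpha_{j+1}\alpha_{j+2}-n(a_j)\big)c_j+\sum\big(\overline{a_{j+1}a_{j+2}}-\alpha_ja_j\big)[j],\\
N(x)&=\alpha_1\alpha_2\alpha_3-\sum\alpha_jn(a_j)+t(a_1a_2a_3).
\end{split}
\end{equation}

\head{Algebraic groups and isotopes} The group $\Str(A)$ of norm similarities is connected reductive, with center the homotheties $\Gm$. The multiplier of $g$ is denoted by $\nu(g)$. The kernel $\Isom(A)$ of $\nu$ is the commutator subgroup, and is simply connected of type $E_6$. The stabilizer of $1$ is $\Aut(A)$, and every simple group of type $F_4$ is of this form. Ordinary type, as in $Str(A)$, denotes the group of $k$-points. If $g^*$ is the transpose of $g\in\Str(A)$ with respect to $T$ and $g^\sharp=\nu(g)(g^*)^{-1}$, then $g^\sharp\in\Str(A)$ and
\begin{equation}\label{sharp}
(gx)^\#=g^\sharp(x^\#),\qquad g^{\sharp\sharp}=\nu(g)g .
\end{equation}

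The pointwise stabilizer of a subalgebra $S$ is denoted by $\Aut(A/S)$. For a cubic \'etale subalgebra $L$, the group $\Aut(A/L)$ is simply connected of type $D_4$. Over $k_s$ it acts on $C[1],C[2],C[3]$ by the vector and half-spin representations.

For invertible $p\in A$, let $A^{[p]}$ be the {\bf isotope with unit} $p$. Its norm is $N(p)^{-1}N$ and its adjoint is $x\mapsto N(p)^{-1}U_p(x^\#)$. It is an Albert algebra with the same groups $\Str(A)$ and $\Isom(A)$ as $A$. An {\bf isotopic embedding} of a cubic \'etale algebra $L$ in $A$ is an isomorphism $\iota$ from $L$ onto a cubic \'etale subalgebra of an isotope of $A$. That isotope is then $A^{[\iota(1)]}$.

\head{Nine-dimensional subalgebras} A {\bf Freudenthal subalgebra} will always mean a subalgebra $S\subset A$ that becomes isomorphic to $M_3(k_s)_+$ over $k_s$. Such an $S$ is the algebra $(B,\sigma)_+$ of symmetric elements in a central simple algebra $B$ of degree $3$ over a quadratic \'etale $k$-algebra $K$, with an involution $\sigma$ of the second kind (\cite{GPR}, Exc. 55.12). The inclusion of $S$ extends to an isomorphism of $A$ with a second Tits construction $J(B,\sigma,u,\mu)=S\oplus B$ (\cite{McC}, Thm. 9). Put $\sigma_u=Int(u)\circ\sigma$. We use the following four facts, which hold in every characteristic.
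\begin{enumerate}
\item[(S1)] $\Aut(A/S)\cong{\bf SU}(B,\sigma_u)$, a group of dimension $8$ and rank $2$ (\cite{KMRT}, \S 39.B; \cite{Th2}, Prop. 3.1).
\item[(S2)] Every isomorphism between two Freudenthal subalgebras of $A$ extends to an automorphism of $A$ (\cite{PST}, Thm. 3.1; \cite{P}, Thm. 5.2).
\item[(S3)] For $b\in B^*$, the map $x\mapsto bx\sigma(b)$ on $S$ extends to an element of $Str(A)$ (\cite{GP}, Prop. 7.2.4; \cite{Th2}, \S 4). One extension is $(x,y)\mapsto(bx\sigma(b),\sigma(b)^\#yq)$, where $q\in U(B,\sigma_u)$ has the same reduced norm as $\sigma(b)^{-1}b$. Such a $q$ exists by (\cite{P}, Lemma 5.4).
\item[(S4)] Some isotope of $S$ is a first Tits process $J(L,\mu)$, with $L$ cubic \'etale and $\mu\in k^*$ (\cite{P}, Thms. 2.10 and 3.1). Here $J(L,\mu)=L\oplus L\oplus L$ has unit $(1,0,0)$ and norm
$$N_L(x)+\mu N_L(y)+\mu^{-1}N_L(z)-T_L(xyz).$$
\end{enumerate}

\head{Rationality} Connected reductive groups of rank at most $2$, in particular tori of dimension at most $2$, are rational (\cite{V}, \cite{CP}). If $k$ is infinite, the $k$-points of a connected reductive group are Zariski dense (\cite{B}, 18.3).

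\vskip2mm
We can now state the results. In all of them $k$ is an arbitrary field and $A$ is an arbitrary Albert algebra over $k$. The first is our {\bf Main theorem}.

\begin{theorem}\label{main}
The groups $\Str(A)$, $\Isom(A)$ and $\Str(A)/\Gm$ are $k$-rational.
\end{theorem}

\begin{theorem}\label{F4}
The group $\Aut(A)$ is $k$-rational, and so is $\Aut(A/L)$ for every cubic \'etale subalgebra $L\subset A$. In particular, every simple group of type $F_4$ is rational.
\end{theorem}

\begin{theorem}\label{SN}
Let $\iota,\iota'$ be isotopic embeddings of a cubic \'etale algebra $L$ in $A$. Then there are $g\in Str(A)$ and $\lambda\in L$ with $N_L(\lambda)=1$ such that $\iota'(\ell)=g(\iota(\lambda\ell))$ for all $\ell\in L$.
\end{theorem}

\begin{corollary}\label{E78}
Every simple group over $k$ with Tits index $E^{78}_{8,2}$ or $E^{78}_{7,1}$ is $k$-rational.
\end{corollary}

Suppose that $k$ is finite. The groups in Theorems \ref{main} and \ref{F4} are then split, or quasi-split and simply connected, so they are rational by the Bruhat decomposition. Theorem \ref{SN} follows from Lang's theorem, since the transporter from $\iota$ to $\iota'$ is a homogeneous space under a connected group of type $D_4$. The indices in Corollary \ref{E78} do not occur. {\it From now on $k$ is infinite.}

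\section{\bf Automorphisms and rationality}
Let $L\subset A$ be a cubic \'etale subalgebra and $V=L^\perp$, so that $A=L\oplus V$. Following Springer (see \cite{SV}), for $\ell\in L$ and $v\in V$ we put
$$\ell\cdot v=-\ell\times v,\qquad v^\#=-Q(v)+\beta(v)\quad(Q(v)\in L,\ \beta(v)\in V).$$
In coordinates adapted to $L$, with $\ell=\sum\alpha_jc_j$ and $v=\sum v_j[j]$, we have
$$\ell\cdot v=\sum\alpha_jv_j[j],\qquad Q(v)=\sum n(v_j)c_j,\qquad\beta(v)=\sum\overline{v_{j+1}v_{j+2}}\,[j].$$
Thus $V$ is an $L$-module and $Q$ is a quadratic form over $L$. By (\ref{coord}),
\begin{equation}\label{springer}
\begin{split}
(\ell+v)^\#&=\big(\ell^\#-Q(v)\big)+\big(\beta(v)-\ell\cdot v\big),\\
N(\ell+v)&=N(\ell)-T(\ell,Q(v))+N(v).
\end{split}
\end{equation}
We call $v\in V$ {\bf regular} if $N(Q(v))\neq0$ and $N(v)^2\neq4N(Q(v))$. The regular elements form a nonempty open subset of $V$, stable under $L^*$. Put
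$$S_v=L+L\cdot v+L\cdot\beta(v).$$

\begin{lemma}\label{regular}
Let $v\in V$.
\begin{enumerate}
\item $S_v$ is the subalgebra generated by $L$ and $v$.
\item If $v$ is regular, then $S_v$ is a Freudenthal subalgebra.
\item If $v$ is regular and $v'\in V$ satisfies $Q(v')=Q(v)$ and $N(v')=N(v)$, then $hv=v'$ for some $h\in Aut(A/L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $q=Q(v)$, $\theta=N(v)$ and $w=\beta(v)$. We claim that for $a,b\in L$
\begin{equation}\label{table}
\begin{split}
Q(a\cdot v+b\cdot w)&=a^2q+\theta ab+b^2q^\#,\\
\beta(a\cdot v+b\cdot w)&=\big(\theta b^\#+(aq)\times b\big)\cdot v+\big(a^\#-qb^\#\big)\cdot w .
\end{split}
\end{equation}
We check this in coordinates. We have $n(w_1)=q_2q_3$ and $n(v_1,w_1)=\theta$. The alternative and Moufang laws give
$$\overline{v_2w_3}=(v_1v_2)\overline{v_2}=q_2v_1,\qquad\overline{w_2v_3}=\overline{v_3}(v_3v_1)=q_3v_1,$$
$$\overline{w_2w_3}=(v_1v_2)(v_3v_1)=\theta v_1-q_1w_1.$$
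These relations and their cyclic permutations prove (\ref{table}). By (\ref{springer}) and (\ref{table}), $S_v$ is stable under $\#$, and (1) follows.

Let $v$ be regular. The Gram determinant of $v,w$ for the polar form of $Q$ is $4N(q)-\theta^2\in k^*$. So $v,w$ are linearly independent over $L$, and $\dim S_v=9$. If $v'$ is as in (3), then by (\ref{springer}) and (\ref{table}) the linear bijection
$$\ell+a\cdot v+b\cdot\beta(v)\longmapsto\ell+a\cdot v'+b\cdot\beta(v')$$
preserves $1$ and $\#$. It is therefore an isomorphism $S_v\to S_{v'}$.

Over $k_s$ we can choose such a $v'$ in $\mathcal H_3(k_s\times k_s)\cong M_3(k_s)_+$, where $k_s\times k_s\subset C$. Indeed, let $r_1$ be a root of the separable polynomial $X^2-\theta X+N(q)$, let $r_2=r_3=1$, and take $v'_j=(r_j,q_j/r_j)$. Comparing dimensions, we get $S_{v'}=\mathcal H_3(k_s\times k_s)$. This proves (2), and (3) now follows from (S2).
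\end{proof}

\head{Fixed subalgebras} Write ${\bf G}=\Aut(A)$, and let $A^g$ be the subalgebra fixed by $g\in{\bf G}$. A maximal torus of $\Aut(A/L)$ is maximal in ${\bf G}$, and its weights on $V$ are nonzero. So its general element has fixed subalgebra exactly $L$. The conjugates of this torus are dense in ${\bf G}$, hence $\dim A^g\geq3$ for all $g$.

It follows that the spaces $A^g$ form a vector bundle over the open set where $\dim A^g=3$. Therefore the set $\Omega$ of those $g$ for which $A^g$ has dimension $3$ and contains a separable element is open. For $g\in\Omega$ the subalgebra $A^g$ is cubic \'etale, and every cubic \'etale subalgebra of $A_{\kb}$ equals $A^g$ for some $g\in\Omega(\kb)$.

The next proposition plays the role that the variety of maximal tori plays for groups of rank $2$.

\begin{proposition}\label{fibration}
Let $X\subset\Omega$ be a geometrically integral locally closed $k$-subvariety. Let $Z=\{(g,x)\in X\times A\mid gx=x\}$, and let $W$ be the closure of the image of $Z$ in $A$. Let $F=k(W)$, and let $\xi\in A_F$ be the generic point of $W$. Suppose that
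\begin{enumerate}
\item $W$ is $k$-rational, and
\item $X_\xi=\{g\in X_F\mid g\xi=\xi\}$, with its reduced structure, is an $F$-rational variety of dimension $d\geq3$.
\end{enumerate}
Then $X$ is $k$-rational.
\end{proposition}
\begin{proof}
Let $Y$ be the closure of the image of the morphism $X\to Gr(3,A)$, $g\mapsto A^g$. Let $\mathcal T$ be the tautological bundle on $Y$, so that $Z=X\times_Y\mathcal T$. A separable element $x$ of $A^g$ determines $A^g$, which is the span of $1,x,x^\#$. Hence $\mathcal T\to W$ is birational, and $F=k(Y)(t_1,t_2,t_3)$ with the $t_i$ algebraically independent over $k(Y)$.

Let $X_\eta$ be the generic fiber of $X\to Y$. The generic fiber of $Z\to W$ is $X_\eta\times_{k(Y)}F$. It is integral, so it equals $X_\xi$. By (2), over the field $k(Y)$ there are dense open subsets of $X_\eta\times\Af^3$ and of $\Af^d\times\Af^3$ that are isomorphic over $\Af^3$. Since $k(Y)$ is infinite, we may specialize at a rational point of $\Af^3$ over which these open sets have nonempty fibers. Thus $X_\eta$ is rational over $k(Y)$, and
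$$k(X)=k(Y)(s_1,\dots,s_d)\cong k(W)(s_4,\dots,s_d).$$
By (1), this field is purely transcendental over $k$.
\end{proof}

\begin{lemma}\label{rank10}
Let $0\neq y\in A_{\kb}$. The polar form of the quadratic form $q_y(x)=T(x^\#,y)$ has rank at least $10$.
\end{lemma}
\begin{proof}
Separable elements are dense, so the members of frames span $A_{\kb}$. Choose a frame with $T(c_1,y)\neq0$. For $x=\alpha_2c_2+\alpha_3c_3+a[1]$ we have
$$q_y(x)=T(c_1,y)(\alpha_2\alpha_3-n(a)),$$
and this form in $10$ variables has a nondegenerate polar form.
\end{proof}

\begin{theorem}\label{D4}
The group ${\bf H}=\Aut(A/L)$ is $k$-rational.
\end{theorem}
\begin{proof}
{\it Step 1: the choice of $g_0$.} Consider the set of $g\in\Omega$ such that $A^g$ contains an element with regular $V$-component. It is open. It is nonempty, since some separable element has regular $V$-component. Hence it contains a $k$-point $g_0$. Put $M=A^{g_0}$, and fix $x_0\in M$ with regular $V$-component. By Lemma \ref{regular}, the subalgebra generated by $L$ and $M$ has dimension at least $9$.

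We now use the decomposition $A=M\oplus M^\perp$, and write $\beta_M$ for the corresponding map $\beta$. Choose $\ell$ with $L=k[\ell]$ and write $\ell=m+u$ with $m\in M$, $u\in M^\perp$. By Lemma \ref{regular}(1), the subalgebra generated by $L$ and $M$ is $M+M\cdot u+M\cdot\beta_M(u)$. So $u$ and $\beta_M(u)$ are linearly independent over $M$. The same then holds for $u$ and $\beta_M(u)-m\cdot u$, which are the $M^\perp$-components of $\ell$ and $\ell^\#$.

The map $\delta=1-g_0^{-1}$ has kernel $M$, and it induces an injective $M$-linear endomorphism of $M^\perp$. Therefore $y_1=\delta(\ell)$ and $y_2=\delta(\ell^\#)$ lie in $M^\perp$ and are {\it linearly independent over $M$}. They form a $k$-basis of $\Lambda=\delta(L)$. Define
$$W=\{x\in A\mid T(x,y)=T(x^\#,y)=0\ \text{ for all }y\in\Lambda\}.$$
This is the subscheme of the $25$-dimensional space $\Lambda^\perp$ cut out by $q_{y_1}$ and $q_{y_2}$.

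\vskip1mm
{\it Step 2: $W$ is geometrically integral, of dimension $23$.} We work over $\kb$. Since $\Lambda^\perp$ has codimension $2$, Lemma \ref{rank10} shows that for $0\neq y\in\Lambda_{\kb}$ the restriction of $q_y$ to $\Lambda^\perp$ has polar rank at least $6$. In suitable coordinates $q_{y_1}=z_1z_2+q'(z_3,\dots,z_{25})$, where $q'$ has polar rank at least $4$ and so is irreducible.

In the graded domain $R=\kb[z_1,\dots,z_{25}]/(q_{y_1})$, the element $z_1$ is prime and $R[z_1^{-1}]$ is factorial. By Nagata's criterion, $R$ is factorial. The image of $q_{y_2}$ in $R$ is nonzero and irreducible. Otherwise some $q_{y_2}-cq_{y_1}$ would be zero or a product of two linear forms, and would have polar rank at most $2$. So the ideal $(q_{y_1},q_{y_2})$ is prime of height $2$.

\vskip1mm
{\it Step 3: $W$ is $k$-rational.} Let $1,m_1,m_2$ be a basis of $M$. Every $x\in\Lambda^\perp$ can be written uniquely as $x=t_0+t_1m_1+t_2m_2+w$, with $w$ in the $22$-dimensional space $M^\perp\cap\Lambda^\perp$. By (\ref{springer}), the equations of $W$ are
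\begin{equation}\label{linear}
t_1T(w,m_1\cdot y_i)+t_2T(w,m_2\cdot y_i)=T(\beta_M(w),y_i),\qquad i=1,2.
\end{equation}
They are linear in $t_1,t_2$. Let $\Delta(w)$ be the determinant of this system.

By Step 1, the six vectors $y_i$, $m_1\cdot y_i$, $m_2\cdot y_i$ of $M^\perp$ are linearly independent over $k$. So the four entries of $\Delta$ are independent linear forms on $M^\perp\cap\Lambda^\perp$, and $\Delta$ is a quadratic form of polar rank $4$. It is therefore not a linear combination of $q_{y_1}$ and $q_{y_2}$. By Step 2, it does not vanish identically on $W$. On the dense open subset of $W$ where $\Delta\neq0$, we can solve (\ref{linear}) for $t_1,t_2$. Thus $x\mapsto(t_0,w)$ is a birational map from $W$ to $\Af^{23}$.

\vskip1mm
{\it Step 4: the fibers.} For $a\in L$ and $x\in A$ we have $T(x,\delta a)=T(x-g_0x,a)$. Hence
\begin{equation}\label{meaning}
x\in W\iff x-g_0x\in V\ \text{ and }\ x^\#-(g_0x)^\#\in V.
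\end{equation}
Elements of ${\bf H}$ do not change $L$-components. So every $x$ that is fixed by an element of ${\bf H}g_0$ lies in $W$.

Conversely, let $F$ be a field extension of $k$, and let $x=a+v\in W(F)$ with $a\in L_F$ and $v\in V_F$ regular. By (\ref{meaning}), $g_0x=a+v'$ with $v'\in V_F$. By (\ref{meaning}) and (\ref{springer}), $Q(v')=Q(v)$. Since $N(g_0x)=N(x)$, formula (\ref{springer}) also gives $N(v')=N(v)$. By Lemma \ref{regular}(3), there is $h\in{\bf H}(F)$ with $hv'=v$, that is, $hg_0x=x$. The elements of ${\bf H}_Fg_0$ that fix $x$ then form the coset
$$\Aut(A_F/S_v)\,hg_0.$$
By (S1), this coset is an $F$-rational variety of dimension $8$.

Let $X={\bf H}g_0\cap\Omega$, a dense open subset of ${\bf H}g_0$, and let $Z$ be as in Proposition \ref{fibration}. Then $Z$ is irreducible of dimension $28+3=31$, and it maps into $W$. Over the open set where the $V$-component is regular, the fibers have dimension at most $8$. This open set contains the image of $(g_0,x_0)\in Z$. Since $\dim W=23$, the map $Z\to W$ is dominant.

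Now take $F=k(W)$ and $x=\xi$ above. We see that $X_\xi$ is a nonempty open subset of an $F$-rational variety of dimension $8$. By Step 3 and Proposition \ref{fibration}, $X$ is $k$-rational, and hence so is ${\bf H}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{F4}]
It remains to treat ${\bf G}$. We apply Proposition \ref{fibration} to $X=\Omega$. Here $W=A$, and $\xi$ is a separable element of $A_F$, where $F=k(A)$. The variety $X_\xi$ is a nonempty open subset of $\Aut(A_F/F[\xi])$. This group has dimension $28$, and it is $F$-rational by Theorem \ref{D4}.
\end{proof}

\section{\bf Norm similarities and isotopic embeddings}
Let $L$ be a cubic \'etale algebra. Call two isotopic embeddings $\iota,\iota':L\to A$ {\bf equivalent} if $\iota'(\ell)=g(\iota(\lambda\ell))$ for some $g\in Str(A)$ and $\lambda\in L^*$. This is an equivalence relation. We may always arrange that $N_L(\lambda)=1$. Indeed,
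\begin{equation}\label{normone}
\lambda=N_L(\lambda)\lambda^{-2}\lambda_1,\qquad\text{where }\lambda_1=\lambda^3/N_L(\lambda)\text{ has norm }1,
\end{equation}
and multiplication by $N_L(\lambda)\lambda^{-2}$ on $\iota(L)$ is induced by a scalar multiple of a $U$-operator of $A^{[\iota(1)]}$. So Theorem \ref{SN} says that any two isotopic embeddings are equivalent.

\head{Triangles} A {\bf triangle} is a triple $e=(e_1,e_2,e_3)$ in $A_{k_s}$, or in $A_{\kb}$, such that $e_j^\#=0$ and $p=e_1+e_2+e_3$ is invertible.

A triangle is a frame of $A^{[p]}$. To see this, compute in $A^{[p]}$. We have $e_j^\#=0$, so $N(\sum\alpha_je_j)=\alpha_1\alpha_2\alpha_3$ and $T(e_j,1)=1$. The identities $1^\#=1$ and $1\times e_j=1-e_j$ then give $e_{j+1}\times e_{j+2}=e_j$.

By coordinatization, $\Str(A)$ therefore acts transitively on triangles, over $k_s$ and over $\kb$. An isotopic embedding of $L$ is determined by the images of the three primitive idempotents of $L_{k_s}$. In this way isotopic embeddings correspond to {\bf $L$-triangles}, that is, triangles in $A_{k_s}$ whose members are permuted by $Gal(k_s/k)$ in the same way as those idempotents.

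The following lemma is essentially (\cite{GP}, Thm. 5.2.7). We include a proof.

\begin{lemma}\label{nine}
Let $L\subset S\subset A$, with $S$ a Freudenthal subalgebra. Every isotopic embedding $\iota':L\to A$ with image in $S$ is equivalent to the inclusion.
\end{lemma}
\begin{proof}
Write $S=(B,\sigma)_+$, with $K$ the center of $B$. Let $e$ be the triangle of $\iota'$ and $p=\iota'(1)$. In each factor of $B\otimes_kk_s=M_3(k_s)\times M_3(k_s)$, the elements $e_jp^{-1}$ are three matrices of rank one with sum $1$. So they are orthogonal idempotents. Hence $\ell\mapsto\iota'(\ell)p^{-1}$ extends to an embedding of $L\otimes K$ as a maximal \'etale subalgebra of $B$.

By the classical Skolem-Noether theorem for maximal \'etale subalgebras, $\iota'(\ell)p^{-1}=b\ell b^{-1}$ for some $b\in B^*$. Put $\lambda=b^{-1}p\,\sigma(b)^{-1}$. Then $\iota'(\ell)=b\,\ell\lambda\,\sigma(b)$, so $\ell\lambda$ is symmetric for all $\ell\in L$. Thus $\lambda$ is symmetric and commutes with $L$, which forces $\lambda\in L^*$. We conclude by (S3).
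\end{proof}

\head{Inscribed triangles} Let $c$ and $e$ be triangles. We say that $e$ is {\bf inscribed} in $c$ if
$$e_j\in(c_{j+1}\times c_{j+2})\times A\qquad(j=1,2,3),$$
with scalars extended as needed. Geometrically, each vertex of $e$ lies on the corresponding side of $c$. By (\ref{sharp}), this relation is invariant under $\Str(A)$.

Let $p=c_1+c_2+c_3$, and take coordinates in $A^{[p]}$ adapted to the frame $c$. By (\ref{sharp}) and (\ref{coord}), $e$ is inscribed in $c$ exactly when
\begin{equation}\label{inscribed}
e_j=\alpha_jc_{j+1}+\alpha_j'c_{j+2}+v_j[j]\qquad(j=1,2,3)
\end{equation}
for some scalars $\alpha_j,\alpha'_j$ and some $v_j\in C$. For an element of this shape, the condition $e_j^\#=0$ reads $\alpha_j\alpha'_j=n(v_j)$.

The element $v=\sum v_j[j]$ is the component of $e_1+e_2+e_3$ orthogonal to the span of $c$ in $A^{[p]}$. We say that $e$ is {\bf regularly inscribed} in $c$ if $v$ is regular. This notion is invariant under $\Str(A)$. It is not affected by rescaling the $e_j$, which only rescales the $v_j$. Nor is it affected by rescaling the $c_j$: over $\kb$ this is achieved by the $U$-operator of a diagonal element, which acts on each $C[j]$ by a scalar.

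\begin{lemma}\label{step}
If an $L$-triangle $e$ is regularly inscribed in an $L$-triangle $c$, then the corresponding isotopic embeddings are equivalent.
\end{lemma}
\begin{proof}
Passing to an isotope, we may assume that $c$ corresponds to an inclusion $L\subset A$. The element $v$ is the $V$-component of $e_1+e_2+e_3\in A$, so it is defined over $k$. By Lemma \ref{regular}, $S_v$ is a Freudenthal subalgebra. Since $v_j[j]=c_j\cdot v$, formula (\ref{inscribed}) shows that $e_j\in S_v\otimes k_s$. Now apply Lemma \ref{nine}.
\end{proof}

For two triangles $e$ and $f$, put
$$m_j=e_j\times f_j,\qquad c_j=m_{j+1}\times m_{j+2}.$$
Thus $m_j$ is the line joining $e_j$ and $f_j$, and $c$ consists of the intersection points of these lines.

\begin{lemma}\label{circum}
Fix a triangle $f$ in $A_{\kb}$. For all $e$ in a nonempty open subset of the variety of triangles, $c$ is a triangle in which both $e$ and $f$ are regularly inscribed.
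\end{lemma}
\begin{proof}
By (\ref{rank1}), $m_j^\#=0$. So $m$ is a triangle under the open condition $N(m_1+m_2+m_3)\neq0$, which we now assume. Then $m$ is the image of a frame under some $g\in\Str(A)$. By (\ref{sharp}), $c$ is the image of that frame under $g^\sharp$, and $c_{j+1}\times c_{j+2}=\nu(g)m_j$. In particular $c$ is a triangle.

Choose $z$ with $T(m_j,z)=1$. By (\ref{rank1}),
$$e_j=m_j\times(e_j\times z),\qquad f_j=m_j\times(f_j\times z).$$
So $e$ and $f$ are inscribed in $c$. Their being regularly inscribed is a further open condition on $e$.

It remains to see that these conditions can be satisfied. Since $\Str(A)$ is transitive on triangles and respects the construction up to scalars, it is enough to find one suitable pair $(e,f)$. Fix a frame $c'$. The triples of the form (\ref{inscribed}) relative to $c'$, with $\alpha_j\alpha_j'=n(v_j)$, form an irreducible variety $I$, a product of three quadric cones. For $e,f\in I$, the element $e_j\times f_j$ is a scalar multiple of $c'_j$. Each of the following open conditions on $(e,f)\in I\times I$ is nonempty:
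\begin{itemize}
\item $e$ and $f$ are triangles, and $e_j\times f_j\neq0$ for all $j$ (take $e_j=c'_{j+1}$ and $f_j=c'_{j+2}$);
\item the elements $v$ attached to $e$ and $f$ are regular (every $v$ occurs).
\end{itemize}
So some pair satisfies both. For this pair each $c_j$ is a nonzero multiple of $c_j'$, and $e,f$ are regularly inscribed in $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SN}]
Let $f$ and $e$ be the $L$-triangles of $\iota$ and $\iota'$. The set of $g\in\Str(A)$ for which $ge$ lies in the open set of Lemma \ref{circum} is open and nonempty. So it contains a $k$-point, and we may assume that $e$ itself lies in that open set. The formulas for $m$ and $c$ are compatible with all permutations of the indices, so $c$ is an $L$-triangle. By Lemma \ref{step}, both $\iota$ and $\iota'$ are equivalent to the embedding defined by $c$.
\end{proof}

For a suitable $L$ the factor $\lambda$ can be removed.

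\begin{theorem}\label{strong}
Suppose that $A$ contains a first Tits process $S=J(L,\mu)$ as a Freudenthal subalgebra. Then, for every field extension $F$ of $k$, the group $\Str(A)(F)$ acts transitively on the isotopic embeddings of $L_F$ in $A_F$.
\end{theorem}
\begin{proof}
The hypothesis is preserved by base change, so we may take $F=k$. Identify $L$ with the first summand of $S$. By Theorem \ref{SN}, it suffices to show that for $\lambda\in L$ of norm $1$, multiplication by $\lambda$ on $L$ extends to an element of $Str(A)$.

The map $(x,y,z)\mapsto(\lambda x,y,\lambda^{-1}z)$ preserves the norm of $S$ and fixes the invertible element $p=(0,1,0)$. So it is an automorphism of the Freudenthal subalgebra $S^{[p]}$ of $A^{[p]}$. By (S2), it extends to an automorphism of $A^{[p]}$, which belongs to $Str(A)$.
\end{proof}

\section{\bf Rationality results}
In this section we prove the main theorem. By Lemma \ref{regular}, $A$ contains a Freudenthal subalgebra. The three groups in Theorem \ref{main} do not change when $A$ is replaced by an isotope. By (S4), we may therefore assume that $J(L,\mu)\subset A$, as in Theorem \ref{strong}.

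Let $\iota:L\to A$ be the inclusion and ${\bf H}=\Aut(A/L)$. Then ${\bf H}$ is the stabilizer of $\iota$ in $\Str(A)$. Let $E\subset Hom_k(L,A)$ be the orbit of $\iota$. It is a smooth, geometrically integral variety, and its points over a field $F$ are the isotopic embeddings of $L_F$ in $A_F$.

\begin{lemma}\label{E}
There are a $k$-vector space $\mathcal U$ of dimension $51$ and a linear map $\pi:Hom_k(L,A)\to\mathcal U$ whose restriction to $E$ is birational.
\end{lemma}
\begin{proof}
Over $k_s$, identify $Hom(L,A)$ with the space of triples $(e_1,e_2,e_3)$, and use coordinates adapted to $L$. Let $\pi_j$ be the projection of $A_{k_s}$ onto the $17$-dimensional space $k_sc_j+C[j+1]+C[j+2]$, with kernel $c_j\times A_{k_s}$. The map $(e_j)\mapsto(\pi_je_j)$ is Galois equivariant, so it descends to a linear map $\pi$ over $k$.

Let $x=\sum\alpha_jc_j+\sum a_j[j]$ with $\alpha_1\neq0$. By (\ref{coord}) and the alternative laws, $x^\#=0$ holds if and only if
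$$\alpha_2=n(a_3)/\alpha_1,\qquad\alpha_3=n(a_2)/\alpha_1,\qquad a_1=\overline{a_2a_3}/\alpha_1 .$$
So $\pi_1$ maps the set of these $x$ isomorphically onto the open set $\alpha_1\neq0$ in its target. The same holds for $\pi_2$ and $\pi_3$. Since $E$ is open in the variety of triples with $e_j^\#=0$ and contains $(c_1,c_2,c_3)$, the map $\pi|_E$ is birational over $k_s$, and hence over $k$.
\end{proof}

\begin{lemma}\label{sphere}
Let $\Sigma\subset A$ be the hypersurface $N(x)=1$. Then $\Sigma\times\Af^1\sim\Af^{27}$.
\end{lemma}
\begin{proof}
The variety $\Sigma$ is smooth, and it is geometrically irreducible because it is an orbit of $\Isom(A)$. Let $Y\subset Gr(3,A)$ be the closure of the set of cubic \'etale subalgebras. As in the proof of Proposition \ref{fibration}, the map $x\mapsto k[x]$ identifies $A$ birationally with the tautological bundle on $Y$. So $Y\times\Af^3\sim\Af^{27}$.

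The restriction of this map to $\Sigma$ is dominant. Its generic fiber is open in the norm one torus of a cubic \'etale $k(Y)$-algebra. This torus has dimension $2$, so it is rational. Hence $\Sigma\sim Y\times\Af^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega:\Str(A)\to E$ be the map $g\mapsto g\circ\iota$. Let $E'\subset E$ be an integral locally closed subvariety such that $\omega^{-1}(E')$ is integral. Theorem \ref{strong}, applied to the field $k(E')$, gives a rational section $s$ of $\omega$ over $E'$. The maps
$$(e,h)\mapsto s(e)h,\qquad g\mapsto\big(\omega(g),\,s(\omega(g))^{-1}g\big)$$
are mutually inverse birational maps between $E'\times{\bf H}$ and $\omega^{-1}(E')$. By Theorem \ref{D4},
\begin{equation}\label{product}
\omega^{-1}(E')\sim E'\times\Af^{28}.
\end{equation}

{\it The group $\Str(A)$.} Take $E'=E$, which is rational by Lemma \ref{E}.

\vskip1mm
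{\it The group $\Str(A)/\Gm$.} Let $\varphi$ be a nonzero linear form on $\mathcal U$, and let $E'=\{e\in E\mid\varphi(\pi e)=1\}$. Scalar multiplication identifies $\Gm\times E'$ with a dense open subset of $E$, and $\Gm\times\omega^{-1}(E')$ with a dense open subset of $\Str(A)$. So both $E'$ and $\omega^{-1}(E')$ are integral, and $\omega^{-1}(E')\sim\Str(A)/\Gm$. Since $\pi$ commutes with scalars, $E'$ is birational to the hyperplane $\varphi=1$. Now apply (\ref{product}).

\vskip1mm
{\it The group $\Isom(A)$.} Let $E'=\{e\in E\mid N(e(1))=1\}$. Since $\nu(g)=N(g(1))$, we have $\omega^{-1}(E')=\Isom(A)$. Let $A^*$ be the variety of invertible elements of $A$. For $a\in A^*$ put $r(a)=N(a)U_a^{-1}$, a similarity with multiplier $N(a)$; compare (\cite{Th2}, \S 5). Consider
$$D=\{(e,a)\in E\times A^*\mid N(e(1))=N(a)\}.$$
We have isomorphisms
$$E'\times A^*\to D,\quad(e,a)\mapsto(r(a)\circ e,\,a),$$
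$$E\times\Sigma\to D,\quad(e,x)\mapsto(e,\,r(e(1))x).$$
So $E'$ is integral and $E'\times\Af^{27}\sim E\times\Sigma$. By (\ref{product}) and Lemmas \ref{E} and \ref{sphere},
$$\Isom(A)\sim E'\times\Af^{28}\sim E\times\Sigma\times\Af^1\sim\Af^{51}\times\Af^{27}.\qedhere$$
\end{proof}

\section{\bf Groups with index $E^{78}_{8,2}$ and $E^{78}_{7,1}$}
The passage to the anisotropic kernel is standard; it is used for $R$-equivalence in (\cite{Th2}, \S\S 6, 7).

\begin{proof}[Proof of Corollary \ref{E78}]
Let $G$ be a simple group with one of these indices, and let ${\bf S}$ be a maximal $k$-split torus of $G$. Let ${\bf Z}$ be the centralizer of ${\bf S}$. The open Bruhat cell is isomorphic to ${\bf U}^-\times{\bf Z}\times{\bf U}$, where the unipotent groups ${\bf U}^-$ and ${\bf U}$ are affine spaces as varieties (\cite{B}, \S 21). By Hilbert's Theorem 90, ${\bf Z}\sim{\bf S}\times{\bf Z}/{\bf S}$. So it suffices to prove that ${\bf Z}/{\bf S}$ is rational.

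The commutator subgroup of ${\bf Z}$ is of type $E_6$, and its simply connected cover is $\Isom(A)$ for an Albert division algebra $A$ (\cite{T}, 3.3). Since the rank of $G$ is $6+\dim{\bf S}$, the maximal central torus of ${\bf Z}$ is ${\bf S}$. Therefore ${\bf Z}/{\bf S}$ is the quotient of $\Isom(A)$ by a subgroup scheme of its center $\mu_3$. It is thus isomorphic to $\Isom(A)$ or to $\Str(A)/\Gm$. Both are rational by Theorem \ref{main}.
\end{proof}

\section{\bf $R$-triviality and weak approximation}
\begin{corollary}\label{conseq}
Let $G$ be one of the groups in Theorem \ref{main}, Theorem \ref{F4} or Corollary \ref{E78}; for instance, any simple group of type $F_4$. Then
\begin{enumerate}
\item $G(F)/R=\{1\}$ for every field extension $F$ of $k$;
\item $G(k)$ is dense in $\prod_vG(k_v)$, where $v$ runs over any finite set of pairwise inequivalent nontrivial absolute values of $k$.
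\end{enumerate}
\end{corollary}
\begin{proof}
Rationality is preserved by field extensions, and a rational group has trivial group of $R$-equivalence classes (\cite{V}, \S 16). Weak approximation holds for affine spaces, and it is a birational invariant of smooth varieties.
\end{proof}

\head{Remark} By Gille's theorem (\cite{G}, Thm. 7.2) and the appendix by Weiss to (\cite{ACP1}), part (1) gives a new proof of the Kneser-Tits conjecture for the indices $E^{78}_{8,2}$ and $E^{78}_{7,1}$, and of the Tits-Weiss conjecture. These were first established in (\cite{ACP1}, \cite{Th3}).

\begin{thebibliography}{KMRT}
\bibitem[ACP1]{ACP1} S. Alsaody, V. Chernousov, A. Pianzola, {\it On the Tits-Weiss conjecture and the Kneser-Tits conjecture for $E^{78}_{7,1}$ and $E^{78}_{8,2}$} (with an appendix by R. M. Weiss), Forum Math. Sigma 9 (2021), e75; arXiv:1911.12908.
\bibitem[ACP2]{ACP2} S. Alsaody, V. Chernousov, A. Pianzola, {\it $R$-triviality of groups of type $F_4$ arising from the first Tits construction}, arXiv:1911.12910.
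\bibitem[B]{B} A. Borel, {\it Linear algebraic groups}, 2nd ed., Springer, 1991.
\bibitem[CP]{CP} V. Chernousov, V. Platonov, {\it The rationality problem for semisimple group varieties}, J. Reine Angew. Math. 504 (1998), 1--28.
\bibitem[GP]{GP} S. Garibaldi, H. P. Petersson, {\it Outer automorphisms of algebraic groups and a Skolem-Noether theorem for Albert algebras}, Doc. Math. 21 (2016), 917--954.
\bibitem[GPR]{GPR} S. Garibaldi, H. P. Petersson, M. L. Racine, {\it Albert algebras over commutative rings}, Cambridge Univ. Press, 2024.
\bibitem[G]{G} P. Gille, {\it Le probl\`eme de Kneser-Tits}, Ast\'erisque 326 (2009), 39--81.
\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, {\it The book of involutions}, Amer. Math. Soc., 1998.
\bibitem[McC]{McC} K. McCrimmon, {\it The Freudenthal-Springer-Tits constructions revisited}, Trans. Amer. Math. Soc. 148 (1970), 293--314.
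\bibitem[PST]{PST} R. Parimala, R. Sridharan, M. Thakur, {\it A classification theorem for Albert algebras}, Trans. Amer. Math. Soc. 350 (1998), 1277--1284.
\bibitem[P]{P} H. P. Petersson, {\it Structure theorems for Jordan algebras of degree three over fields of arbitrary characteristic}, Comm. Algebra 32 (2004), 1019--1049.
\bibitem[SV]{SV} T. A. Springer, F. D. Veldkamp, {\it Octonions, Jordan algebras and exceptional groups}, Springer, 2000.
\bibitem[Th1]{Th1} M. Thakur, {\it Automorphisms of Albert algebras and a conjecture of Tits and Weiss}, arXiv:1008.2919.
\bibitem[Th2]{Th2} M. Thakur, {\it $R$-triviality of some exceptional groups}, arXiv:1704.07811.
\bibitem[Th3]{Th3} M. Thakur, {\it Albert algebras and the Tits-Weiss conjecture}, arXiv:1911.04976.
\bibitem[Th4]{Th4} M. Thakur, {\it On $R$-triviality of $F_4$}, arXiv:1912.01433.
\bibitem[Th5]{Th5} M. Thakur, {\it On $R$-triviality of $F_4$-II}, arXiv:2001.09749.
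\bibitem[T]{T} J. Tits, {\it Strongly inner anisotropic forms of simple algebraic groups}, J. Algebra 131 (1990), 648--677.
\bibitem[V]{V} V. E. Voskresenskii, {\it Algebraic groups and their birational invariants}, Amer. Math. Soc., 1998.
\end{thebibliography}
\end{document}
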